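\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\bS}{\mathbf S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Pointwise convergence in the nilpotent Roth theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the averages $\frac1N\sum_{n<N}f(T^nx)g(S^nx)$ converge almost everywhere whenever $T$ and $S$ generate a nilpotent group. This answers the pointwise question of Bergelson and Leibman for the averages in their nilpotent Roth theorem.
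\end{abstract}

\maketitle

\section{Introduction}

Let $T$ and $S$ be invertible measure preserving transformations of a probability space $(X,\Sigma,\mu)$. We do not assume that they commute. Consider the averages
$$A_N(f,g)(x):=\frac1N\sum_{n=0}^{N-1}f(T^nx)g(S^nx).$$
Their behavior in norm was determined by Bergelson and Leibman.

\begin{theorem}[Nilpotent Roth theorem, \cite{BL1}]\label{BL}
If $T$ and $S$ generate a nilpotent group and $f,g\in L^\infty(X)$, then $A_N(f,g)$ converges in $L^2(X)$.
\end{theorem}

Walsh \cite{Wa} extended this to any number of functions and to polynomial iterates. See \cite{KKS} for recent work on the limits of such averages. Some hypothesis on the group is necessary.

\begin{theorem}[\cite{BL2}]\label{BLneg}
Every finitely generated solvable group of exponential growth has a measure preserving action and elements $T,S$ such that $A_N(f,g)$ diverges in $L^2(X)$ for some bounded $f,g$.
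\end{theorem}

The question of almost everywhere convergence was raised in \cite[Section 5.5]{BL1}. In its general form it is known as the Furstenberg--Bergelson--Leibman conjecture, see \cite{BMSW}. Bourgain \cite{Bo2} proved that $A_N(f,g)$ converges almost everywhere when $T$ and $S$ are powers of one transformation, and variational estimates for that case are in \cite{BD}. Commuting transformations with polynomial iterates of distinct degrees are treated in \cite{KMT} and \cite{KMPWW}. For two commuting transformations and linear iterates there are norm-variation estimates \cite{DKST}, and the related maximal triangular Hilbert transform was recently bounded in \cite{OA1}. There are also pointwise theorems for special systems, such as distal \cite{DS} or mixing \cite{OA2} ones.

Beyond commuting transformations, the closest result is due to Ionescu, Magyar, Mirek and Szarek \cite{IMMS}. It concerns polynomial averages of a single function in groups of step two. To our knowledge, almost everywhere convergence of $A_N(f,g)$ in general systems was open for every nonabelian free nilpotent group, including the Heisenberg group. We prove it in every step.

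\begin{theorem}\label{main}
Assume that the group generated by $T$ and $S$ has a nilpotent subgroup of finite index. Let $1\le p,q\le\infty$ with $\frac1p+\frac1q\le1$. Then for each $f\in L^p(X)$ and $g\in L^q(X)$ the averages $A_N(f,g)$ converge almost everywhere.
\end{theorem}

The range of exponents cannot be enlarged, as one sees by taking $T=S$ ergodic and $0\le fg\notin L^1$. A finitely generated solvable group is either virtually nilpotent or of exponential growth, by the Milnor--Wolf theorem. So Theorems \ref{BLneg} and \ref{main} decide the pointwise question for all such groups. Commuting pairs are included in Theorem \ref{main}, but our concern is with those that do not commute. We do not treat polynomial iterates or more than two functions.

Theorem \ref{main} will follow from a bound on fluctuations. For a sequence $(a_k)$, let $\cN_\eta(a_k)$ be the supremum of all $n$ for which there are $k_0<\dots<k_n$ with $|a_{k_i}-a_{k_{i-1}}|>\eta$ for $1\le i\le n$. Let $\Z_2$ be the group of $2$-adic integers, with Haar probability measure $dz$, and let $z_k\in[0,2^k)$ be the residue of $z$ modulo $2^k$. Put
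$$B_k(x,z):=2^{-k}\sum_{n=-z_k}^{2^k-1-z_k}f(T^nx)g(S^nx).$$

\begin{theorem}\label{jump}
For each $s\ge1$ there is $C=C(s)$ with the following property. If $T,S$ generate a nilpotent group of step at most $s$, if $f,g:X\to[-1,1]$ are measurable and if $0<\eta<1$, then
$$(\mu\times dz)\{(x,z):\cN_\eta(B_k(x,z))>C\eta^{-C}\}\le\eta.$$
\end{theorem}

The plan of the proof is taken from Demeter's work \cite{De} on the Return Times Theorem, which builds on \cite{DLTT}. Each average is kept as a single piece. The functions are split into layers according to size, and a Bessel inequality bounds the number of trees in a layer. Outside an exceptional set, only a controlled number of trees lie above a point. A multi-frequency lemma handles all of them at once, with a loss that is outweighed by the size. We follow this plan, but the wave packets of \cite{De} are not available here. Their place is taken by arbitrary bounded functions, and two further ingredients are needed.

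The first is a substitute for the multi-frequency lemma. It says that the inner products of $N$ functions, computed across scales, can be kept stable by assigning to each function a set of exceptional scales whose size is on average polylogarithmic in $N$. Like Bourgain's lemma \cite{Bo1} it uses the Rademacher--Menshov argument, with the orthogonality now supplied by the entropy of a Gram matrix.

The second deals with noncommutativity. In a box of $\Z^2$ each row meets each column. In a nonabelian nilpotent group, a $T$-orbit meets only a vanishing fraction of the nearby $S$-orbits. We show that the incidences nevertheless have good expansion, through a Waring type bound valid in every step. A Waring problem in step two plays a related role in \cite{IMMS}. A stopping time argument then carries each large average to a scale at which the expansion can be used.

\section{Discretization}

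Let $\Gamma$ be the free nilpotent group of step $s$ on two generators, again called $T$ and $S$. All implicit constants may depend on $s$. Let $\Gamma=\Gamma_1\supset\Gamma_2\supset\dots$ be the lower central series, so that $\Gamma_i/\Gamma_{i+1}\cong\Z^{r_i}$, and put $D=\sum_iir_i$. We use the right invariant word metric $d(\gamma,\gamma')=|\gamma'\gamma^{-1}|$. By the Bass--Guivarc'h theorem \cite{Ba}, a ball of radius $R\ge1$ has cardinality comparable to $R^D$. In particular, the Hardy--Littlewood maximal operator on $\Gamma$ is of weak type $(1,1)$.

Let $\sigma:\Gamma\to\Z$ be the homomorphism with $\sigma(T)=\sigma(S)=1$. A \emph{$T$-segment of level $k\ge0$} is a set $\{T^n\gamma:0\le n<2^k\}$ with $2^k\mid\sigma(\gamma)$. We define $S$-segments in the same way, and regard the two kinds as distinct even at level $0$. Write $I_k(\gamma)$ and $J_k(\gamma)$ for the $T$-segment and the $S$-segment of level $k$ containing $\gamma$. The map $\sigma$ sends both bijectively onto the same dyadic interval.

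We also need an analog of dyadic cubes. The following is a self-similar tiling of the kind studied in \cite{St}.

\begin{lemma}\label{cells}
There are nested partitions of $\Gamma$ into \emph{cells} of levels $k=0,1,\dots$ with the following properties. A cell $Q$ of level $k$ has $2^{kD}$ elements and diameter $O(2^k)$. The map $\sigma$ sends the uniform measure on $Q$ to the uniform measure on a dyadic interval of length $2^k$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the endomorphism with $\Delta T=T^2$ and $\Delta S=S^2$. It acts on $\Gamma_i/\Gamma_{i+1}$ as multiplication by $2^i$. Hence it is injective and $\Delta\Gamma$ has index $2^D$. Since $\sigma(\Delta\Gamma)=2\Z$, we can choose a set $\mathcal R$ of representatives of the left cosets of $\Delta\Gamma$ with $\sigma(\mathcal R)\subset\{0,1\}$. Left multiplication by $T$ permutes the cosets and changes parity, so the two values occur equally often. Each element of $\Gamma$ has a unique expression
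$$\rho_0\,\Delta(\rho_1)\cdots\Delta^{k-1}(\rho_{k-1})\,\Delta^k(\gamma),\qquad\rho_j\in\mathcal R,\ \gamma\in\Gamma.$$
A cell is obtained by fixing $\gamma$. The claims follow from $|\Delta^j\rho|\le2^j|\rho|$ and $\sigma\circ\Delta=2\sigma$.
\end{proof}

A segment $I$ and a cell $Q$ are \emph{adjacent} if they have the same level $k$, if $\sigma(I)=\sigma(Q)$, and if $d(I,Q)\le2^k$. We will use the following facts freely.
\begin{itemize}
\item If $I$ and $Q$ are adjacent, so are their parents.
\item If two segments of level $k$ meet, and one of them meets a cell $Q$ of level $k$, then both are adjacent to $Q$.
\item A segment is adjacent to $O(1)$ cells. The union $Q^*$ of all segments adjacent to $Q$ has diameter $O(2^k)$ and meets $O(1)$ cells of level $k$.
\end{itemize}

For $f:\Gamma\to\R$ and a segment $I$, let $f_I$ be the function on $\sigma(I)$ with $f=f_I\circ\sigma$ on $I$. Inner products and norms of functions on a dyadic interval refer to its uniform probability measure. The model averages are
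$$a_k(f,g)(\gamma):=\ip{f_{I_k(\gamma)}}{g_{J_k(\gamma)}}.$$

\begin{theorem}\label{model}
Let $Q_0$ be a cell of level $K$, let $f,g:\Gamma\to[-1,1]$ and let $0<\eta<1$. Then
$$|\{\gamma\in Q_0:\cN_\eta\big((a_k(f,g)(\gamma))_{0\le k\le K}\big)>C\eta^{-C}\}|\le\eta|Q_0|,$$
where $C$ depends only on $s$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{jump}]
After removing a null set, $\Gamma$ acts on $X$. For $x\in X$ put $\tilde f(\gamma)=f(\gamma x)$ and $\tilde g(\gamma)=g(\gamma x)$. Then $a_k(\tilde f,\tilde g)(\gamma)=B_k(\gamma x,\sigma(\gamma))$. If $x$ has law $\mu$ and $\gamma$ is independent and uniform in $Q_0$, then $(\gamma x,\sigma(\gamma)\bmod2^K)$ has the law of $(x,z_K)$. Integrate Theorem \ref{model} in $x$ and let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume first that the group is nilpotent and that $f,g$ take values in $[-1,1]$. The set where $\cN_\eta(B_k)=\infty$ has measure at most $\eta$ and grows as $\eta$ decreases, so it is null. Thus for almost every $x$ the limit $L(z)=\lim_kB_k(x,z)$ exists for almost every $z$. Fix such an $x$.

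If $z\ne-1$ then $|B_k(x,z+1)-B_k(x,z)|\le2^{1-k}$ for large $k$. So $L$ is constant, by the ergodicity of $z\mapsto z+1$. On the set $\{z:z_k\le\eta2^k\}$, which has measure at least $\eta$, we have $|B_k(x,z)-A_{2^k}(f,g)(x)|\le2\eta$. Hence
$$|A_{2^k}(f,g)(x)-L|\le2\eta+\eta^{-1}\int|B_k(x,z)-L|\,dz,$$
and $A_{2^k}(f,g)(x)\to L$.

For $b\ge1$, $A_{bN}(f,g)$ is the mean over $0\le r<b$ of the averages $A_N(f\circ T^r,g\circ S^r)$ formed with $T^b$ and $S^b$. So $A_{b2^k}(f,g)$ converges almost everywhere as $k\to\infty$. By Theorem \ref{BL} the limit does not depend on $b$. Given $b_0$, each large $N$ satisfies $b2^k\le N<(b+1)2^k$ with $b_0\le b<2b_0$, and then $|A_N-A_{b2^k}|\le2/b_0$. This gives convergence of the full sequence.

If the group is only virtually nilpotent, then $T^b,S^b$ generate a nilpotent group for some $b$, and the same splitting applies. For unbounded functions we may assume $\frac1p+\frac1q=1$. H\"older's inequality and the maximal ergodic theorems for $T$ and $S$ then justify approximation by bounded functions.
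\end{proof}

It remains to prove Theorem \ref{model}. From now on $Q_0$ is fixed, and all segments and cells have level at most $K$. For a set $E\subset\Gamma$ and a collection $\bS$ of sets we write
$$m(E)=\frac{|E|}{|Q_0|},\qquad\|\bS\|=\sum_{I\in\bS}m(I).$$
A segment is \emph{relevant} if its ancestor of level $K$ meets $Q_0$. Let $\Omega$ be the union of the cells of level $K$ within distance $2^{K+1}$ of $Q_0$. Then $m(\Omega)\lesssim1$, and every cell adjacent to a relevant segment lies in $\Omega$.

\section{Trees}

We will approximate $f_I$ by a function which is chosen from a short list and which seldom changes as $I$ shrinks.

\begin{definition}[Fields]
A \emph{$T$-field} $F$ assigns to each $T$-segment $I$ a function $F_I:\sigma(I)\to[-1,1]$, with $F_I=0$ unless $I$ is relevant. A segment $I$ of level less than $K$ is a \emph{break} of $F$ if $F_I$ is not the restriction of the function assigned to the parent of $I$. A segment of level $K$ is a break if $F_I\ne0$. We define $S$-fields in the same way. For a $T$-field $F$ and an $S$-field $G$ put
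$$a_k(F,G)(\gamma):=\ip{F_{I_k(\gamma)}}{G_{J_k(\gamma)}}.$$
\end{definition}

\begin{definition}[Complexity]
A \emph{dictionary} $\cD$ is a finite set of functions $\Gamma\to[-1,1]$ supported in $\Omega$, one of which is $0$. A function $\phi$ on $\sigma(Q)$ is \emph{available} on the cell $Q$ if some $\Phi\in\cD$ equals $\phi\circ\sigma$ on $Q$. A field $F$ is \emph{drawn from} $\cD$ if $F_I$ is available on $Q$ whenever $I$ and $Q$ are adjacent. For $L\ge1$, a field has \emph{complexity at most $L$} if it is drawn from a dictionary with at most $e^L$ elements and its collection $\mathbf B$ of breaks satisfies $\|\mathbf B\|\le L$.
\end{definition}

\begin{definition}[Size]
A field $F$ has \emph{size at most $\eps$} if for each cell $Q$ and each $\phi:\sigma(Q)\to[-1,1]$
$$\sum\{|I|:I\text{ adjacent to }Q,\ |\ip{F_I}{\phi}|>\eps\}\le e^{-1/\eps}|Q|.$$
\end{definition}

\begin{definition}[Trees]
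The \emph{tree} with \emph{top} $(Q,\phi)$, where $\phi:\sigma(Q)\to[-1,1]$, consists of the segments adjacent to $Q$ and all their descendants.
\end{definition}

The function $\phi$ plays the part of the top frequency of a tree in \cite{De}. The next result is the corresponding selection algorithm, with its Bessel inequality. The truncated updates in the proof are those of \cite{TTV}. The same statement holds for $S$-fields.

\begin{proposition}\label{trees}
Let $f:\Gamma\to[-1,1]$, $0<\eps\le\frac12$ and $L\ge1$, and let $\cD$ be a dictionary with at most $e^L$ elements. One can find a $T$-field $F$ and divide the relevant $T$-segments into \emph{retained} and \emph{discarded} ones, so that descendants of discarded segments are discarded and the following hold.
\begin{enumerate}
\item The union of the discarded segments has measure $O(\eps)$, and $F$ has complexity $O(\eps^{-4}L)$.
\item For each cell $Q$ and each $\phi:\sigma(Q)\to[-1,1]$, the retained segments $I$ adjacent to $Q$ with $|\ip{f_I-F_I}{\phi}|>\eps$ have total cardinality at most $e^{-1/\eps}|Q|$.
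\item If a retained segment $I$ meets a cell $Q$ of the same level, and $\phi$ is available on $Q$ from $\cD$, then $|\ip{f_I-F_I}{\phi}|\le\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
Only relevant $T$-segments are considered. For each $\Phi\in\cD$ and each maximal cell $Q\subset\Omega$ on which $\Phi$ has the form $\phi\circ\sigma$, we select at the outset the tree with top $(Q,\phi)$. The cells of these tops have total measure $O(e^L)$.

Process the levels in the order $K,K-1,\dots,0$. Initially $F_I$ is zero if $I$ has level $K$, and is inherited from the parent otherwise. Let $\psi(t)$ be the point of $[-1,1]$ nearest to $t$. If $|\ip{f_I-F_I}{\phi}|>\eps$, to \emph{update} $I$ with $\phi$ means to replace $F_I$ by $\psi(F_I\pm\eps\phi)$, where the sign is that of the inner product. At the current level, perform the following moves for as long as one is possible.
\begin{itemize}
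\item If $I$ belongs to a selected tree with top $(Q,\phi)$, and $|\ip{f_I-F_I}{\phi|_{\sigma(I)}}|>\eps$, update $I$ with $\phi$.
\item If a pair $(Q,\phi)$ of this level violates (2), with all segments counted, select the tree with this top and update all the offending segments with $\phi$.
\end{itemize}

An update lowers $\|f_I-F_I\|_2^2$ by at least $\eps^2$, since $|f_I|\le1$. The sum of $m(I)\|f_I-F_I\|_2^2$ over the current level starts at $O(1)$ and is unchanged by passing to children. So the process stops, and
\begin{equation}\label{bessel}
\sum_{\text{updates}}m(I)\lesssim\eps^{-2}.
\end{equation}
A move of the second type updates segments of total cardinality more than $e^{-1/\eps}|Q|$. Therefore the cells of all selected tops have total measure $O(e^L+\eps^{-2}e^{1/\eps})$. Property (2) holds by construction. So does (3), because the function $\phi$ in (3) is the restriction of the top of an initial tree containing $I$.

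We now discard. A \emph{copy} of a top $(Q,\phi)$ is a pair $(Q',\phi)$ such that some relevant segment is adjacent to both $Q$ and $Q'$. Each top has $O(1)$ copies. Let $N=\lceil\eps^{-1}(e^L+\eps^{-2}e^{1/\eps})\rceil$. Call a cell \emph{crowded} if it is contained in the cells of more than $N$ copies. The union of the crowded cells has measure $O(\eps)$.

Discard $I$, together with its descendants, if it is adjacent to a crowded cell or if more than $\eps^{-3}$ updates were made on $I$ and its ancestors. Segments of the first kind lie in the sets $Q^*$ with $Q$ a maximal crowded cell. With \eqref{bessel}, this shows that the discarded segments cover a set of measure $O(\eps)$. Redefine $F_I=0$ on them. Each break of $F$ is an updated segment or a maximal discarded one, so the breaks have total measure $O(\eps^{-2})$.

The copies whose cells are not crowded can be colored with $N$ colors so that copies of one color have disjoint cells. To do so, color greedily, starting from the largest cells. For each color $c$, let $\Phi_c$ equal $\phi\circ\sigma$ on $Q'$ for each copy $(Q',\phi)$ of that color, and $0$ elsewhere.

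Suppose that $I$ is retained and adjacent to $Q$. Then neither $Q$ nor any ancestor of $Q$ is crowded. Each top used to update $I$ or an ancestor of $I$ has a copy whose cell contains $Q$. So $F$ is drawn from the dictionary of all functions obtained from $0$ by at most $\eps^{-3}$ operations $\Phi\mapsto\psi(\Phi\pm\eps\Phi_c)$. This dictionary has at most $(2N+1)^{\eps^{-3}}\le\exp(O(\eps^{-4}L))$ elements.
\end{proof}

\section{A result on Gram matrices}

For cells $Q'\subseteq Q$, let $[Q',Q)$ be the set of cells $Q''$ with $Q'\subseteq Q''\subsetneq Q$. We use the same notation for segments of one kind.

\begin{theorem}\label{gram}
Let $N\ge2$ and $0<\eta<1$. Consider at most $N$ functions $\Phi_\alpha:\Omega\to\R$ and weights $w_\alpha\in[1/N,1]$ with $\Phi_\alpha^2\le w_\alpha$. For a cell $Q\subset\Omega$ let $M_Q(\alpha,\beta)$ be the mean of $\Phi_\alpha\Phi_\beta$ over $Q$. There are collections $\cL_\alpha$ of cells with
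$$\sum_\alpha w_\alpha\|\cL_\alpha\|\lesssim\eta^{-2}\log^3(N/\eta)\Big(1+\sum_\alpha\int\Phi_\alpha^2\,dm\Big)$$
such that, whenever $Q'\subseteq Q$ and $[Q',Q)$ misses $\cL_\alpha\cup\cL_\beta$,
$$|M_Q(\alpha,\beta)-M_{Q'}(\alpha,\beta)|\le\eta\sqrt{w_\alpha w_\beta}.$$
\end{theorem}

\begin{proof}
Define stopping cells as follows. Generation $0$ consists of the cells of level $K$ in $\Omega$. Generation $t+1$ consists of the maximal cells $Q'$ which lie in a cell $Q$ of generation $t$ and satisfy $\|M_{Q'}-M_Q\|_{HS}>\eta/(4N)$. Let $t(\gamma)$ be the last generation that covers $\gamma$. Put
$$M_t(\gamma)=M_Q+N^{-1}\mathrm{Id},$$
where $Q$ is the cell of generation $t$ containing $\gamma$ if $t\le t(\gamma)$, and $Q=\{\gamma\}$ otherwise. By optional stopping, $M_t$ is a matrix martingale. It is eventually constant, and its eigenvalues lie in $[1/N,N+1]$. Orthogonality of its increments gives $\int t(\gamma)\,dm\lesssim N^4\eta^{-2}$. Fix a power of two $R$ with $N^5\eta^{-2}\le R<2N^5\eta^{-2}$.

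Let $v_{\alpha,t}$ be column $\alpha$ of $M_t^{1/2}$. Then $M_t(\alpha,\beta)=v_{\alpha,t}\cdot v_{\beta,t}$ and $|v_{\alpha,t}|^2\le2w_\alpha$. For each $\alpha$ we mark some stopping cells. A cell of generation $t$ is marked if $R$ divides $t$, or if
$$|v_{\alpha,t}-v_{\alpha,t'}|>\eta\sqrt{w_\alpha}/12,$$
where $t'$ is the generation of the smallest marked cell strictly containing it. Let $\cL_\alpha$ consist of the marked cells of positive generation.

Suppose that $[Q',Q)$ misses $\cL_\alpha\cup\cL_\beta$. Replacing $Q$ and $Q'$ by the smallest stopping cells containing them changes the two entries by at most $\eta/(2N)\le\frac\eta2\sqrt{w_\alpha w_\beta}$ in total. These two stopping cells lie in the same smallest $\alpha$-marked cell. Hence their vectors $v_\alpha$ differ by at most $\eta\sqrt{w_\alpha}/6$, and similarly for $\beta$. Their entries thus differ by at most $\frac{\sqrt2}3\eta\sqrt{w_\alpha w_\beta}$. This proves the second assertion.

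To count the marks we use Klein's inequality in the form
$$\|A^{1/2}-B^{1/2}\|_{HS}^2\le\tr(A\log A-A\log B-A+B),$$
for positive definite $A,B$. Indeed, let $e_i$ and $e_j'$ be orthonormal eigenbases of $A$ and $B$, with eigenvalues $x_i$ and $y_j$. The two sides are the sums, with weights $|e_i\cdot e_j'|^2$, of $(\sqrt{x_i}-\sqrt{y_j})^2$ and of $x_i\log(x_i/y_j)-x_i+y_j$. The inequality holds term by term, because $\log(x/y)\ge2(1-\sqrt{y/x})$.

Take $A=M_{(i+1)h}$ and $B=M_{ih}$, where $h\ge1$. By the martingale property, the right side has the same integral as $\tr(A\log A)-\tr(B\log B)$. The sum over $i$ telescopes. All eigenvalues have logarithm $O(\log N)$, so
\begin{equation}\label{entropy}
\sum_{i\ge0}\sum_\alpha\int|v_{\alpha,(i+1)h}-v_{\alpha,ih}|^2\,dm\lesssim\log N\Big(1+\sum_\alpha\int\Phi_\alpha^2\,dm\Big).
\end{equation}

The marks at positive multiples of $R$ contribute at most $NR^{-1}\int t(\gamma)\,dm\lesssim1$ to $\sum_\alpha w_\alpha\|\cL_\alpha\|$. Let $n_\alpha(\gamma)$ count the other cells of $\cL_\alpha$ containing $\gamma$. Their intervals $[t',t)$ are disjoint and have length at most $R$. Each is a disjoint union of $O(\log R)$ dyadic intervals. By the Cauchy--Schwarz inequality,
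$$\eta^2w_\alpha n_\alpha\lesssim\log R\sum_{h=1,2,4,\dots,R}\ \sum_{i\ge0}|v_{\alpha,(i+1)h}-v_{\alpha,ih}|^2.$$
Sum over $\alpha$, integrate, and apply \eqref{entropy}.
\end{proof}

We next transfer this to fields. The weights will record how often each element of the dictionary is in use.

\begin{proposition}\label{lists}
Let the $T$-field $F$ and the $S$-field $G$ have complexity at most $L$, and let $0<\eta<1$. Write $H_I$ for $F_I$ or $G_I$, according to the kind of $I$. There is a finite collection $\bS$ of segments, containing all breaks, with $\|\bS\|\lesssim L^5\eta^{-3}$ and the following property.

Let $I'$ and $J'$ be segments, of the same kind or not, adjacent to a common cell. Let $I\supseteq I'$ and $J\supseteq J'$ be ancestors of a common level. If $[I',I)$ and $[J',J)$ miss $\bS$, then
$$|\ip{H_I}{H_J}-\ip{H_{I'}}{H_{J'}}|\le\eta.$$
\end{proposition}

\begin{proof}
Both fields are drawn from one dictionary $\{\Phi_1,\dots,\Phi_{N_0}\}$. Allowing repetitions, we take $N_0$ to be a power of two with $2\le N_0\le4e^L$. For each break $I$ and each adjacent cell $Q$, choose an index $i(I,Q)$ with $\Phi_{i(I,Q)}=H_I\circ\sigma$ on $Q$. Put
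$$b_i=\sum1_I,$$
the sum being over all such pairs $(I,Q)$ with $i(I,Q)=i$. Then $\sum_i\int b_i\,dm\lesssim L$.

If a segment $I$ is neither a break nor a descendant of one, then $H_I=0$. Otherwise, for $Q$ adjacent to $I$, set $i(I,Q)=i(I_1,Q_1)$. Here $I_1$ is the smallest break among $I$ and its ancestors, and $Q_1\supseteq Q$ has the level of $I_1$. We still have $\Phi_{i(I,Q)}=H_I\circ\sigma$ on $Q$.

For $Q\subset\Omega$ let $w_i(Q)$ be the least $w\in\{N_0^{-1},2N_0^{-1},4N_0^{-1},\dots,1\}$ such that
$$w\ge\min\Big(1,\ \max_{Q_1\supseteq Q}\frac1{|Q_1|}\sum_{\gamma\in Q_1^*}b_i(\gamma)\Big).$$
This weight does not decrease as $Q$ shrinks. Since $|Q^*|\lesssim|Q|$,
\begin{equation}\label{usage}
\sum\{|I|:I\text{ adjacent to }Q,\ i(I,Q)=i\}\lesssim w_i(Q)|Q|.
\end{equation}
Let $\mathcal M_{i,w}$ be the collection of maximal cells with $w_i(Q)\ge w$, and let $O_{i,w}$ be their union. For $w>N_0^{-1}$, the weak type inequality gives $w\,m(O_{i,w})\lesssim\int b_i\,dm$. There are $O(L)$ values of $w$, and the smallest one contributes $O(1)$ in total, so
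$$\sum_{i,w}w\,m(O_{i,w})\lesssim L^2.$$

Apply Theorem \ref{gram} with $N=N_0^2$ to the functions $\Phi_{i,w}=\sqrt w\,\Phi_i1_{O_{i,w}}$, with weights $w$. We obtain collections $\cL_{i,w}$. Let $\bS$ consist of the breaks and of all $I$ that have an adjacent cell $Q$ with
$$Q\in\cL_{i,w}\cup\mathcal M_{i,w},\qquad\text{where }i=i(I,Q),\ w=w_i(Q).$$
By \eqref{usage},
$$\|\bS\|\lesssim L+\sum_{i,w}w(\|\cL_{i,w}\|+\|\mathcal M_{i,w}\|)\lesssim L^5\eta^{-3}.$$

Now let $I',J'$ be adjacent to $Q'$, and let $Q\supseteq Q'$ have the level of $I$ and $J$. If $I$ is neither a break nor a descendant of one, then $H_I$ and $H_{I'}$ vanish and there is nothing to prove. The same applies to $J$. Otherwise, follow the adjacent pairs from $(I,Q)$ down to $(I',Q')$. Since $[I',I)$ misses $\bS$, the index $i$ and the weight $w$ stay constant, and $[Q',Q)$ misses $\cL_{i,w}$. The same holds for $J$, with some $i',w'$. By Lemma \ref{cells}, the means of $\Phi_{i,w}\Phi_{i',w'}$ over $Q$ and $Q'$ are $\sqrt{ww'}\ip{H_I}{H_J}$ and $\sqrt{ww'}\ip{H_{I'}}{H_{J'}}$. Theorem \ref{gram} finishes the proof.
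\end{proof}

\section{Estimates at a single scale}

Fix a level $k$ and put $N=2^k$. Let $\Pi_T$ and $\Pi_S$ be the orthogonal projections on $\ell^2(\Gamma)$ given by averaging over the $T$-segments and the $S$-segments of level $k$. Put $P=\Pi_T\Pi_S\Pi_T$.

\begin{theorem}\label{waring}
There is an integer $l=l(s)\ge2$ such that the kernel of $P^l$ is $O(N^{-D})$.
\end{theorem}

\begin{proof}
Let $\mu_T$ be the uniform probability measure on $\{T^n:|n|<N\}$, define $\mu_S$ likewise, and put $\nu=\mu_T*\mu_S*\mu_T$. The kernel of $P$ is at most $8$ times that of left convolution by $\nu$. So it suffices to show that $\|\nu^{*l}\|_\infty\lesssim N^{-D}$ for some $l$. We use induction on $s$. The case $s=1$ is clear.

Let $s\ge2$. The subgroup $Z=\Gamma_s\cong\Z^r$ is central, and $\bar\Gamma=\Gamma/Z$ is free nilpotent of step $s-1$, with growth exponent $\bar D=D-sr$. By induction, the image $\bar\nu$ of $\nu$ satisfies $\|\bar\nu^{*l_0}\|_\infty\lesssim N^{-\bar D}$ for some $l_0$.

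Write $e(t)=e^{2\pi it}$. For $\theta\in\widehat Z\cong\TT^r$, let $\pi_\theta$ be the unitary representation of $\Gamma$ by left translation on the space of functions $h$ with
$$h(\gamma\zeta)=e(-\theta(\zeta))h(\gamma)\quad(\zeta\in Z),\qquad|h|\in\ell^2(\bar\Gamma).$$
Then $\pi_\theta(\zeta)=e(\theta(\zeta))$ for $\zeta\in Z$. Take the Fourier transform along the cosets of $Z$. The transform of $\nu^{*l_0}$ is dominated by $\bar\nu^{*l_0}$, so Plancherel's theorem gives
$$\|\nu^{*2(l_1+l_0)}\|_\infty\le\|\nu^{*(l_1+l_0)}\|_2^2\lesssim N^{-\bar D}\int_{\TT^r}\|\pi_\theta(\nu)\|^{2l_1}\,d\theta.$$
We may take $l_1$ large. It is thus enough to prove that for $0<\delta<1$
\begin{equation}\label{major}
|\{\theta:\|\pi_\theta(\nu)\|>\delta\}|\lesssim\delta^{-O(1)}N^{-sr}.
\end{equation}

Let $\theta$ be in this set and write $\pi=\pi_\theta$. Since $\pi(\nu)$ is self-adjoint, there is a unit vector $v$ with $|\ip{\pi(\nu)^{l_0}v}{v}|>\delta^{l_0}$. The function $\varphi(\gamma)=|\ip{\pi(\gamma)v}{v}|^2$ is well defined on $\bar\Gamma$. Its mean with respect to $\bar\nu^{*l_0}$ is at least $\delta^{2l_0}$. Hence its sum over a ball of radius $O(N)$ about the identity of $\bar\Gamma$ is $\gtrsim\delta^{2l_0}N^{\bar D}$.

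Fix $U\in\{T,S\}$ and $u\in\Gamma_{s-1}$, and allow constants to depend on $u$. Put $N'=N^{s-1}$. In $\bar\Gamma$ we have $\Delta u=u^{2^{s-1}}$. Writing $j\le N'$ in base $2^{s-1}$, we see that $u^j$ has length $O(N)$ in $\bar\Gamma$. Now sum $\varphi(U^n\gamma u^j)$ over $\gamma$ in a larger ball of radius $O(N)$, and average in $n$ and $j$. We find $\gamma$ with
\begin{equation}\label{grid}
\frac1N\sum_{n=1}^N\frac1{N'}\sum_{j=1}^{N'}|\ip{\pi(u)^jv}{v_n}|^2\gtrsim\delta^{2l_0},\qquad v_n=\pi(U^n\gamma)^{-1}v.
\end{equation}

Let $\rho$ and $\rho_n$ be the spectral measures of $v$ and $v_n$ for the unitary operator $\pi(u)$. The map $\gamma'\mapsto[\gamma',u]=\gamma'u\gamma'^{-1}u^{-1}$ is a homomorphism into $Z$. Therefore $\rho_n$ is the translate of $\rho$ by $n\alpha+\theta([\gamma,u])$, where $\alpha=\theta([U,u])$.

Split $\TT$ into arcs $\omega$ of length $1/N'$. The numbers $\ip{\pi(u)^jv}{v_n}$ are the Fourier coefficients of a measure $\lambda_n$ with $|\lambda_n|(\omega)^2\le\rho(\omega)\rho_n(\omega)$. Using the Fej\'er kernel, the inner average in \eqref{grid} is
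$$\lesssim\iint\frac{d|\lambda_n|(t)\,d|\lambda_n|(t')}{(1+N'\|t-t'\|)^2}\lesssim\sum_\omega\rho(\omega)\rho_n(\omega)\le(\rho\times\rho_n)\{\|t-t'\|\le1/N'\}.$$
Average in $n$ and recall that $\rho$ is a probability measure. It follows that some arc of length $2/N'$ contains $n\alpha$ for at least $\kappa N$ values of $n\in[1,N]$, where $\kappa=c\delta^{2l_0}$ and $0<c<1$ is a constant.

We conclude by Vinogradov's argument. Assume first that $\kappa^2N\ge16$. Two of these values of $n$ differ by some $1\le q\le2/\kappa$, so $\beta:=\|q\alpha\|\le2/N'\le2/N$. Some residue class modulo $q$ contains at least $\kappa^2N/2$ of the values. Hence that many of the points $t\beta\in[0,2]$, $0\le t\le N$, lie in one arc of length $2/N'$ modulo $1$. If $\beta>0$, the number of such points is at most $4(1+2/(N'\beta))$. Thus $\beta\le32\kappa^{-2}N^{-s}$. So $\alpha$ lies in a set, independent of $\theta$, of measure $O(\kappa^{-2s}N^{-s})$. If $\kappa^2N<16$ this last statement is trivial.

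The commutators $[U,u]$ generate $Z$, so we can fix $r$ linearly independent ones. Evaluation of $\theta$ on them is a surjective endomorphism of $\TT^r$, and it preserves Haar measure. This proves \eqref{major}.
\end{proof}

We record two consequences. The second passes from correlation along the edges of a graph to correlation of typical pairs, in the spirit of \cite{BRS}. By symmetry, it also holds with $T$ and $S$ exchanged.

\begin{corollary}\label{single}
{\rm(a)} Let $E$ be a union of $T$-segments and $E'$ a union of $S$-segments, all of level $k$. If $|E|,|E'|\le\delta2^{kD}$, then $|E\cap E'|\lesssim\delta^{1+1/(2l)}2^{kD}$.

{\rm(b)} Let $F$ be a $T$-field of size at most $\eps<1$, and let $p\ge2$ be an even integer. For an $S$-segment $J$ of level $k$ put
$$\Psi(J)=\frac1{|J|}\sum_{\gamma,\gamma'\in J}\ip{F_{I_k(\gamma)}}{F_{I_k(\gamma')}}^p.$$
Then for each cell $Q$
$$\sum_{J\text{ adjacent to }Q}\Psi(J)\lesssim_p\eps^{p/l}|Q|.$$
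\end{corollary}

\begin{proof}
(a) The operator $P$ is positive. By Jensen's inequality and Theorem \ref{waring},
$$\|\Pi_S1_E\|_{\ell^2}^2=\ip{P1_E}{1_E}_{\ell^2}\le\ip{P^l1_E}{1_E}_{\ell^2}^{1/l}|E|^{1-1/l}\lesssim\delta^{1/l}|E|.$$
Now use $|E\cap E'|=\ip{\Pi_S1_E}{1_{E'}}_{\ell^2}$.

(b) Let $Q$ have level $k$, and let $B$ be the union of the $T$-segments of level $k$ that meet $Q^*$. It meets $O(1)$ cells of level $k$, and $\sigma(B)=\sigma(Q)$. Define $Y(\gamma,\gamma')=\ip{F_{I_k(\gamma)}}{F_{I_k(\gamma')}}^p$ on $B\times B$, and $Y=0$ elsewhere. By the Schur product theorem $Y$ is positive semidefinite. Its entries are nonnegative, $\tr Y\lesssim|Q|$, and $Y=\Pi_TY\Pi_T$. The size hypothesis with $\phi=F_{I_k(\gamma)}$ bounds each row sum, and hence
$$\|Y\|_{\ell^2\to\ell^2}\lesssim(\eps^p+e^{-1/\eps})|Q|\lesssim_p\eps^p|Q|.$$
Let $P_B=1_BP1_B$. Since $P$ has a nonnegative kernel, Theorem \ref{waring} gives $\tr P_B^l\lesssim1$. By H\"older's inequality for Schatten norms, the sum in question is at most
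$$\tr(\Pi_SY)=\tr(P_BY)\le(\tr P_B^l)^{1/l}\,\|Y\|_{\ell^2\to\ell^2}^{1/l}\,(\tr Y)^{1-1/l}\lesssim_p\eps^{p/l}|Q|.\qedhere$$
\end{proof}

\section{Pointwise estimates outside exceptional sets}

Corollary \ref{single} can be used only on a collection of cells of controlled total measure. The segments given by Proposition \ref{lists} may be spread thinly over many more cells than that. We will therefore follow each of them downwards until it reaches a cell from a suitable small collection.

\begin{theorem}\label{key}
Let $A\ge1$ and $0<\eps<1$. Let the $T$-field $F$ and the $S$-field $G$ have size at most $\eps$ and complexity at most $\eps^{-A}$. Then
$$m\{\gamma:\max_{k\le K}|a_k(F,G)(\gamma)|>3\eps^{1/(4l)}\}\lesssim_A\eps.$$
\end{theorem}

\begin{proof}
Put $\lambda=\eps^{1/(4l)}$ and $a_k=a_k(F,G)$. Let $\bS$ be given by Proposition \ref{lists} with $\eta=\lambda^2$. Then $\|\bS\|\lesssim\eps^{-b}$, where $b=5A+2$. Set
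$$\tau=\eps^{b+1},\qquad\delta=\tau^{2l}.$$

Suppose that $|a_{k_0}(\gamma)|>3\lambda$. Then $I_{k_0}(\gamma)$ is a break or a descendant of one. So there is a least $k\ge k_0$ such that $I_k(\gamma)$ or $J_k(\gamma)$ is in $\bS$. By Proposition \ref{lists}, $|a_k(\gamma)|>2\lambda$. By symmetry, it suffices to bound the measure of the set of $\gamma$ such that
\begin{equation}\label{event}
J_k(\gamma)\in\bS\quad\text{and}\quad|a_k(\gamma)|>2\lambda\quad\text{for some }k.
\end{equation}

\medskip
\noindent\emph{Selection of cells.} Process the levels in the order $K,\dots,0$. A segment of level $k$, of either kind, is \emph{active} if it is in $\bS$ or if its parent survived. A cell $Q$ of level $k$ is \emph{heavy} if the active segments of level $k$ cover at least $\delta|Q|$ of its points. An active segment \emph{stops} if it meets a heavy cell of its level, and \emph{survives} otherwise.

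The surviving segments of level $k$ cover less than a fraction $\delta$ of each cell of level $k$. In particular, nothing survives at level $0$. Along a chain of nested segments, each stop is preceded by, or coincides with, its own member of $\bS$. Hence the collection $\mathcal H$ of heavy cells satisfies
$$\delta\|\mathcal H\|\le\sum_{I\text{ stops}}m(I)\le\|\bS\|.$$
Let $\cQ$ consist of the heavy cells and their parents. Then $\|\cQ\|\lesssim\delta^{-1}\eps^{-b}$.

\medskip
\noindent\emph{The exceptional sets.} Let $\Psi$ be as in Corollary \ref{single}, with $p$ to be chosen. Define
\begin{align*}
E^{(1)}&:=\{\gamma:\text{for some }k,\text{ both }I_k(\gamma)\text{ and }J_k(\gamma)\text{ survive}\},\\
E^{(2)}&:=\bigcup\{J:J\text{ an $S$-segment adjacent to a cell of }\cQ,\ \Psi(J)>\tau^2\lambda^{2p}|J|\}.
\end{align*}
For $\gamma\in E^{(1)}$ take the least such $k$. One of the two segments of level $k-1$ through $\gamma$ stops. So $I_k(\gamma)$ and $J_k(\gamma)$ are both adjacent to some $Q\in\cQ$. The surviving segments adjacent to a given $Q$ cover $O(\delta|Q|)$ points. By Corollary \ref{single}(a),
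$$m(E^{(1)})\lesssim\delta^{1+1/(2l)}\|\cQ\|\lesssim\tau\eps^{-b}=\eps.$$
By Corollary \ref{single}(b),
$$m(E^{(2)})\lesssim_p\tau^{-2}\lambda^{-2p}\eps^{p/l}\|\cQ\|\lesssim\eps^{p/(2l)}\tau^{-2}\delta^{-1}\eps^{-b}\le\eps,$$
once $p$ is large enough in terms of $A$ and $s$.

\medskip
\noindent\emph{The estimate on one segment.} Let $J\in\bS$ be an $S$-segment of level $k$, and put
$$Z_J^\pm=\{\gamma\in J\setminus(E^{(1)}\cup E^{(2)}):\pm a_k(\gamma)>2\lambda\}.$$
We claim that $|Z_J^\pm|\le\tau|J|$. Summing over $J$, this bounds the measure of the set \eqref{event} by $O_A(\eps)+2\tau\|\bS\|\lesssim_A\eps$, as required.

Every chain of descendants of $J$ reaches a segment that stops. So $J$ is partitioned by the maximal $S$-segments $J'\subseteq J$ that are adjacent to a cell of $\cQ$. Fix such a $J'$, of level $k'$. We first check that
\begin{equation}\label{free}
[I_{k'}(\gamma),I_k(\gamma))\text{ misses }\bS\text{ for each }\gamma\in J'\setminus E^{(1)}.
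\end{equation}
This is vacuous if $J'=J$. Otherwise, no segment $J_j(\gamma)$ with $k'\le j\le k$ is adjacent to a heavy cell. For $j>k'$ this follows from maximality. For $j=k'$ it holds because the parent of $J'$ would otherwise be adjacent to a cell of $\cQ$. Thus all these segments are active and survive. For the same range of $j$, the segment $I_j(\gamma)$ meets no heavy cell of level $j$, since $J_j(\gamma)$ would be adjacent to that cell. If $I_j(\gamma)$ were in $\bS$ it would survive, and $\gamma$ would be in $E^{(1)}$. This proves \eqref{free}.

Let $Z=Z_J^\pm\cap J'$, and assume that $Z$ is not empty. We have $\pm\ip{F_{I_k(\gamma)}}{G_J}>2\lambda$ on $Z$, and $\|G_J\|_2\le1$. By the Cauchy--Schwarz inequality,
$$\frac1{|Z|^2}\sum_{\gamma,\gamma'\in Z}\ip{F_{I_k(\gamma)}}{F_{I_k(\gamma')}}\ge4\lambda^2.$$
For $\gamma,\gamma'\in Z$, the segments $I_{k'}(\gamma)$ and $I_{k'}(\gamma')$ both meet $J'$, so they are adjacent to a common cell. By \eqref{free} and Proposition \ref{lists}, replacing $k$ by $k'$ changes each term by at most $\lambda^2$. The new average is at least $\lambda^2$. Jensen's inequality now gives
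$$|Z|^2\lambda^{2p}\le\sum_{\gamma,\gamma'\in Z}\ip{F_{I_{k'}(\gamma)}}{F_{I_{k'}(\gamma')}}^p\le|J'|\Psi(J')\le\tau^2\lambda^{2p}|J'|^2.$$
The last step holds because $J'$ is not contained in $E^{(2)}$. Hence $|Z|\le\tau|J'|$, and the claim follows by summing over $J'$.
\end{proof}

\section{Proof of Theorem \ref{model}}

Put $\eps_j=2^{-2^j}$ for $j\ge0$, and start with $\cD_{-1}=\{0\}$. Given $\cD_{j-1}$, apply Proposition \ref{trees} with $\eps_j$ and $\cD_{j-1}$, to $f$ along $T$-segments and to $g$ along $S$-segments. This gives fields $F^j$ and $G^j$. Let $\cD_j$ be the union of $\cD_{j-1}$ and the dictionaries from which these two fields are drawn. Let $E_j$ be the union of the segments discarded at this stage, so that $m(E_j)\lesssim\eps_j$.

The complexities of $F^j,G^j$ and the number $\log|\cD_j|$ are at most $L_j$, where $L_{-1}=1$ and $L_j\lesssim\eps_j^{-4}L_{j-1}$. Since $\prod_{i\le j}\eps_i^{-1}\le\eps_j^{-2}$, we obtain
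$$L_j\le\eps_j^{-O(1)}.$$

Fix $j\ge2$. For $i<i'$ in $\{j-1,j,j+1\}$, let $F^{i,i'}$ be the field which equals $\frac12(F^{i'}_I-F^i_I)$ on the segments retained at both stages, and is zero elsewhere. Define $G^{i,i'}$ in the same way. If $|\ip{F^{i,i'}_I}{\phi}|>\eps_{j-1}$, then the same inequality holds for $f_I-F_I^i$ or for $f_I-F_I^{i'}$. Also $2e^{-1/\eps}\le e^{-1/(2\eps)}$ for $\eps\le\frac12$. By Proposition \ref{trees}(2), these fields have size at most $2\eps_{j-1}$.

They are drawn from the dictionary of halved differences of elements of $\cD_{j+1}$. Each of their breaks is a break or a maximal discarded segment at one of the two stages. So their complexity is $O(L_{j+1})$, which is at most $(2\eps_{j-1})^{-A}$ for some $A=A(s)$.

On $Q_0\setminus(E_{j-1}\cup E_j\cup E_{j+1})$, bilinearity gives
\begin{align*}
a_k(F^{j+1},G^{j+1})-a_k(F^j,G^j)={}&4a_k(F^{j,j+1},G^{j-1,j+1})+4a_k(F^{j-1,j},G^{j,j+1})\\
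&+2a_k(F^{j,j+1},G^{j-1})+2a_k(F^{j-1},G^{j,j+1}).
\end{align*}
Theorem \ref{key} applies to the first two terms. The fields $F^{j-1}$ and $G^{j-1}$ are drawn from $\cD_{j-1}\subseteq\cD_j$. By Proposition \ref{trees}(3), used at stages $j$ and $j+1$, each of the last two terms is at most $\eps_j+\eps_{j+1}$ in absolute value. Thus, on $Q_0$ outside a set of measure $O(\eps_{j-1})$,
$$\max_{k\le K}|a_k(F^{j+1},G^{j+1})-a_k(F^j,G^j)|\lesssim\eps_{j-1}^{1/(4l)}.$$

When $j$ is large in terms of $|Q_0|$, the set $E_j$ is empty and $e^{-1/\eps_j}|Q_0|<1$. Proposition \ref{trees}(2) then gives $\|f_I-F_I^j\|_1\le\eps_j$ for all relevant $I$, and similarly for $g$. Hence $a_k(F^j,G^j)\to a_k(f,g)$ on $Q_0$. Summing over the layers, we get for each $j\ge2$
\begin{equation}\label{approx}
\max_{k\le K}|a_k(f,g)-a_k(F^j,G^j)|\le C_0\eps_{j-1}^{1/(4l)}
\end{equation}
on $Q_0$ outside a set of measure $O(\eps_{j-1})$. Here $C_0\ge1$ depends only on $s$.

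Given $\eta$, take the least $j\ge2$ for which the right side of \eqref{approx} is at most $\eta$. Then $\eps_{j-1}\le\eta$ and $L_j\lesssim\eta^{-O(1)}$. Let $\bS$ be given by Proposition \ref{lists} for $F^j$, $G^j$ and $\eta$, so that $\|\bS\|\lesssim\eta^{-O(1)}$. If $k'<k$ and the values of $a_k(F^j,G^j)$ and $a_{k'}(F^j,G^j)$ at $\gamma$ differ by more than $\eta$, then $\gamma$ lies in a segment of $\bS$ whose level is in $[k',k)$. Wherever \eqref{approx} holds we therefore have
$$\cN_{3\eta}\big((a_k(f,g)(\gamma))_{k\le K}\big)\le\sum_{I\in\bS}1_I(\gamma).$$
By Chebyshev's inequality, the right side is at most $\|\bS\|/\eta$ outside a set of measure $\eta$. Replacing $\eta$ by a small constant multiple of itself, we obtain Theorem \ref{model}. \qed

\end{document}
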